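\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsfonts}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bd}{\mathrm{Bd}}
\newcommand{\Int}{\mathrm{Int}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}

\begin{document}

\title{Total Curvature of Shortest Paths\\ on Convex Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the total curvature of a shortest path on a convex
hypersurface in $\R^d$ is at most $\sqrt2\cdot4^d$. A universal bound was
known for surfaces in $\R^3$, with the constant $1000^{1000}$, which we
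reduce to $32$. We also show that the best constant grows exponentially
with $d$. The main step is to prove, by means of non-expansive
projections, that the involute of a shortest path is self-contracted.
\end{abstract}

\noindent\textbf{AMS Classification subjects}: Primary: 52A20, 53C45;
Secondary: 53C22, 34A60.\smallskip

\noindent\textbf{Keywords or phrases}: Convex Hypersurfaces; Shortest
Paths; Total Curvature; Generalized Projections; Self-contracted Curves.

\section{Introduction}

Let $K\subset\R^d$, $d\ge2$, be a closed convex set with nonempty
interior. Let $\gamma:[0,L]\to\Bd(K)$ be a \textit{shortest path}, that is,
a unit speed path of least length among the paths in $\Bd(K)$ with the same
ends. Its \textit{total curvature} $\TC(\gamma)$ is the supremum of the sums
of exterior angles of the polygonal lines inscribed in $\gamma$. Our subject
is the constant
\begin{equation}\label{eq1.1}
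\Theta_d=\sup\TC(\gamma),
\end{equation}
where the supremum runs over all such $K$ and $\gamma$. If $\Bd(K)$ is
smooth, then
\begin{equation}\label{eq1.2}
\gamma''(t)+\kappa(t)n(t)=0,\qquad \ip{n(t)}{\gamma'(t)}=0,\qquad
\kappa(t)\ge0,
\end{equation}
where $n(t)$ is the outward unit normal at $\gamma(t)$. Thus
$\TC(\gamma)=\int_0^L\kappa(t)\,dt$ is the total variation of the reaction
that keeps the path on the hypersurface.

The first estimates of this quantity are due to I.~Liberman \cite{Li}; they
deteriorate when $K$ becomes thin. V.~Usov \cite{Us} found the optimal bound
on graphs of convex functions with a given Lipschitz constant.
P.~Agarwal, S.~Har-Peled, M.~Sharir and K.~Varadarajan \cite{AHSV}
conjectured that shortest paths on convex polytopes in $\R^3$ have uniformly
bounded total curvature. I.~B\'ar\'any, K.~Kuperberg and T.~Zamfirescu
\cite{BKZ} confirmed this when the ratio of the circumradius to the inradius
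is bounded. They also showed that $\Theta_3>2\pi$ and that a shortest path
can spiral arbitrarily many times. The conjecture was proved by N.~Lebedeva
and A.~Petrunin \cite{LP}, who obtained $\Theta_3\le1000^{1000}$. Their
argument uses the Gauss--Bonnet formula on the surface. As far as we know,
the finiteness of $\Theta_d$ has remained open for every $d\ge4$.

Our approach has parallels in the theory of the Skorokhod problem.
L.~Maticiuc, A.~R\u{a}\c{s}canu and L.~S\l omi\'nski \cite{MRS} allow the
reflection to be performed by an arbitrary non-expansive retraction onto the
domain, called a \textit{generalized projection}. They obtain such maps by
iterating elementary ones, construct solutions by discretization, and bound
the variation of the reflection term by testing against a ball inside the
domain. To see the analogy for (\ref{eq1.2}), consider the
\textit{involute}
\begin{equation}\label{eq1.3}
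q(t)=\gamma(t)+(L-t)\gamma'(t),\qquad t\in[0,L].
\end{equation}
It solves a Skorokhod problem with zero input in the moving half-space that
supports $K$ at $\gamma(t)$; in other words, it is a sweeping process in the
sense of J.-J.~Moreau \cite{Mo}. Testing against a ball $B(a,r)\subset K$
gives
\begin{equation}\label{eq1.4}
2r\int_0^L(L-t)\kappa(t)\,dt\le|q(0)-a|^2-|q(L)-a|^2,
\end{equation}
which still depends on the inradius.

We remove this dependence. The discretized sweeping process is a generalized
projection onto $K$ which carries $q(t)$ almost to $\gamma(L)$. If $q(t)$ lay
beyond an earlier supporting hyperplane, this projection would turn a
straight segment into a shortcut. Hence the later points of the involute can
serve as test points in place of the ball, which means that $q$ is
self-contracted. This leads to the estimates
\begin{equation}\label{eq1.5}
\pi\cdot5^{(\lfloor d/2\rfloor-1)/2}\le\Theta_d\le\sqrt2\cdot4^d,
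\qquad \Theta_3\le32 .
\end{equation}
So $\Theta_d$ is finite in every dimension and $\log\Theta_d$ is of exact
order $d$. We do not determine $\Theta_3$ or the base of the exponential.

Several ingredients are borrowed. The mean width method for the length of
self-contracted curves is due to P.~Manselli and C.~Pucci \cite{MP}; see
also \cite{DDDL}. We also recall reports of unpublished work of O.~Angel,
S.~Bubeck, T.~Merch\'an and F.~Nazarov giving exponential upper and lower
bounds for this length. We therefore claim no novelty for
Proposition~\ref{prop2.1}, or for the existence of exponentially long
self-contracted curves, which underlies Lemma~\ref{lem4.2}. We prove both
in the form we need. Lemma~\ref{lem3.1} is a relative of Mount's lemma on
source images in unfoldings of polytopes (see \cite{MiP}). The new points
are Lemma~\ref{lem3.2}, the passage from self-contracted curves back to
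shortest paths in Lemma~\ref{lem4.1}, and the resulting bounds
(\ref{eq1.5}).

Section 2 collects facts on projections and self-contracted curves.
Section 3 contains the upper bounds in (\ref{eq1.5}), and Section 4 the
lower bound.

Throughout, $\rho_K(x,y)$ is the infimum of the lengths of paths in $\Bd(K)$
from $x$ to $y$, and $\Pi_D$ is the nearest point projection onto a closed
convex set $D$. For a closed convex cone $C$ we write
$C^*=\{y:\ip{x}{y}\ge0\text{ for all }x\in C\}$. The letter $G$ denotes a
standard Gaussian vector in $\R^d$.

\section{Preliminaries. Projections and self-contracted curves}

\begin{definition}
{\rm Following \cite{MRS}, a map $\Pi:\R^d\to K$ is a \textit{generalized
projection} onto $K$ if it is non-expansive and fixes every point of $K$. We
call it \textit{exterior} if it maps $\R^d\setminus\Int(K)$ into $\Bd(K)$.}
\end{definition}

\begin{remark}\label{rem2.1}
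{\rm (a) The map $\Pi_K$ is an exterior generalized projection. If $\Pi$ is
one and $D\supset K$ is a closed half-space, then so is $\Pi\circ\Pi_D$.
Indeed, $\Pi_D$ fixes $D$ and sends every other point to $\Bd(D)$, which is
disjoint from $\Int(K)$.

(b) An exterior generalized projection maps a path avoiding $\Int(K)$ to a
path in $\Bd(K)$ that is no longer. In particular, a shortest path in
$\Bd(K)$ is also shortest among the paths avoiding $\Int(K)$.}
\end{remark}

\begin{remark}\label{rem2.2}
{\rm We shall use the following known facts.

(a) Total curvature is lower semicontinuous under uniform convergence, since
the angles of an inscribed polygonal line depend continuously on its
vertices. For a $C^2$ unit speed path it equals $\int|\gamma''|$.

(b) Every convex body is a Hausdorff limit of convex bodies with $C^\infty$
boundary (see \cite{Sc}). Its boundary, with the intrinsic metric, is a space
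of nonnegative curvature in the sense of Alexandrov, and shortest paths in
such a space do not branch (see \cite[Chapter 10]{BBI}). Consequently, if
$\gamma:[0,L]\to\Bd(K)$ is a shortest path and $0<a<b<L$, then
$\gamma|_{[a,b]}$ is the only shortest path from $\gamma(a)$ to $\gamma(b)$.

(c) (C.~Rogers and G.~Shephard \cite{RS}.) Every convex body $A\subset\R^d$
satisfies $\mathrm{vol}(A-A)\le\binom{2d}{d}\mathrm{vol}(A)$.

(d) (The Blaschke--Leichtweiss theorem, in the form given by K.~Bezdek
\cite{Be}.) If a nonempty closed set $X\subset S^2$ has spherical diameter at
most $\pi/2$, then the intersection of the closed hemispheres centred at the
points of $X$ has area at least $\pi/2$.}
\end{remark}

Let $p_d$ be the infimum of $\mathbb{P}(G\in C^*)$ over all closed convex
cones $C\subset\R^d$ such that $C\subset C^*$.

\begin{lemma}\label{lem2.1}
\begin{enumerate}
\item[\rm(i)] $p_d\ge\binom{2d}{d}^{-1}$ and $p_3\ge1/8$.
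\item[\rm(ii)] If $C\subset C^*$ and $\xi\in C$, then
$\E\big(\ip{G}{\xi}\mathbf 1_{\{G\in C^*\}}\big)\ge\sqrt{2/\pi}\;p_d\,|\xi|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $B$ be the closed unit ball and $A=C^*\cap B$. Every $x\in B$ is the
orthogonal sum of $\Pi_Cx\in C\subset C^*$ and $x-\Pi_Cx\in-C^*$. Hence
$B\subset A-A$, and Remark~\ref{rem2.2}(c) gives
\[
\mathbb{P}(G\in C^*)=\frac{\mathrm{vol}(A)}{\mathrm{vol}(B)}
\ge\binom{2d}{d}^{-1}.
\]
For $d=3$ and $C\ne\{0\}$, apply Remark~\ref{rem2.2}(d) to $X=C\cap S^2$.

(ii) We may take $|\xi|=1$. Since $\xi\in C^*$, the cone $C^*$ is invariant
under translation by positive multiples of $\xi$. Since $\xi\in C$, it is
contained in $\{x:\ip{x}{\xi}\ge0\}$. So for $y\perp\xi$ the set
$\{r:y+r\xi\in C^*\}$ is either empty or a half-line $[r_0,\infty)$ with
$r_0\ge0$. A standard normal variable conditioned to lie in such a half-line
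has mean at least $\sqrt{2/\pi}$. It remains to integrate over $y$.
\end{proof}

We call a $C^1$ curve $q:[0,L]\to\R^d$ \textit{self-contracted} if
\begin{equation}\label{eq2.1}
\ip{q'(s)}{q(t)-q(s)}\ge0,\qquad 0\le s\le t\le L.
\end{equation}
Equivalently, $s\mapsto|q(s)-q(t)|$ is nonincreasing on $[0,t]$ for every
$t$. Put
\begin{equation}\label{eq2.2}
c_d=\sqrt{\pi/2}\;\frac{\E|G|}{p_d}\,.
\end{equation}

\begin{proposition}\label{prop2.1}
A self-contracted $C^1$ curve contained in a closed ball of radius $R$ has
length at most $c_dR$.
\end{proposition}

\begin{proof}
For $s<L$ let $C_s$ be the closed convex cone generated by the vectors
$q(t)-q(s)$, $t\ge s$. Clearly $q'(s)\in C_s$. If $s\le t\le u$, then
$|q(t)-q(u)|\le|q(s)-q(u)|$, that is,
\[
2\ip{q(t)-q(s)}{q(u)-q(s)}\ge|q(t)-q(s)|^2\ge0 .
\]
Hence $C_s\subset C_s^*$.

Fix $g\in\R^d$ and set $\varphi(s)=\ip{g}{q(s)}$ and
$m(s)=\min_{t\ge s}\varphi(t)$. The function $m$ is Lipschitz and
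nondecreasing, and $m(s)=\varphi(s)$ exactly when $g\in C_s^*$. Two Lipschitz
functions have equal derivatives almost everywhere on the set where they
coincide. Therefore, if $a$ is the centre of the ball,
\[
\int_0^L\ip{g}{q'(s)}\mathbf 1_{\{g\in C_s^*\}}\,ds\le m(L)-m(0)
\le\ip{g}{q(L)-a}+R|g| .
\]
The integrand is nonnegative. Substituting $g=G$, taking expectations and
using Lemma~\ref{lem2.1}(ii), we obtain
$\sqrt{2/\pi}\;p_d\int_0^L|q'(s)|\,ds\le R\,\E|G|$.
\end{proof}

\section{Shortest paths on convex hypersurfaces}

We begin under the following hypothesis, which is removed in
Theorem~\ref{thm3.1}.
\begin{description}
\item[(H)] $K$ is compact and $\Bd(K)$ is of class $C^\infty$.
\end{description}
A shortest path $\gamma$ is then smooth and satisfies (\ref{eq1.2}). Let
\[
D_t=\{x\in\R^d:\ip{n(t)}{x-\gamma(t)}\le0\}\supset K
\]
be the supporting half-space at $\gamma(t)$. By (\ref{eq1.2}), the involute
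(\ref{eq1.3}) satisfies
\begin{equation}\label{eq3.1}
q(t)\in\Bd(D_t),\qquad q'(t)=-(L-t)\kappa(t)n(t),\qquad q(L)=\gamma(L).
\end{equation}

\begin{lemma}\label{lem3.1}
Assume (H). For every $t\in[0,L]$ there is a sequence $\{\Pi^N\}$ of exterior
generalized projections onto $K$ such that $\Pi^N(q(t))\to\gamma(L)$.
\end{lemma}

\begin{proof}
Let $h=(L-t)/N$ and $t_j=t+jh$. By Remark~\ref{rem2.1}(a),
\[
\Pi^N=\Pi_K\circ\Pi_{D_{t_N}}\circ\dots\circ\Pi_{D_{t_1}}
\]
is an exterior generalized projection. Put $y_0=q(t)$ and
$y_j=\Pi_{D_{t_j}}(y_{j-1})$. By (\ref{eq3.1}) and Taylor's formula,
uniformly in $j$,
\[
q(t_{j-1})=q(t_j)+h\mu_jn(t_j)+O(h^2),\qquad
\mu_j=(L-t_j)\kappa(t_j)\ge0 .
\]
The map $\Pi_{D_{t_j}}$ is non-expansive and sends $q(t_j)+h\mu_jn(t_j)$ to
$q(t_j)$. Hence
\[
|y_j-q(t_j)|\le|y_{j-1}-q(t_{j-1})|+O(h^2).
\]
Summing over $j$ gives $|y_N-\gamma(L)|=O(h)$. Since $\Pi_K$ is non-expansive
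and fixes $\gamma(L)$, the same bound holds for $\Pi^N(q(t))=\Pi_K(y_N)$.
\end{proof}

So far we have used only that $\gamma$ is a geodesic. Minimality enters in the
next lemma.

\begin{lemma}\label{lem3.2}
Assume (H). If $\gamma$ is a shortest path, then $q(t)\in D_s$ for all
$0\le s\le t\le L$. In particular, $q$ is self-contracted.
\end{lemma}

\begin{proof}
Suppose that
\begin{equation}\label{eq3.2}
\ip{n(s)}{q(t)-\gamma(s)}>0
\end{equation}
for some $s\le t$. Then the segment from $\gamma(s)$ to $q(t)$ avoids
$\Int(K)$. Apply to it the maps of Lemma~\ref{lem3.1}. They fix $\gamma(s)$,
so by Remark~\ref{rem2.1}(b),
\[
\rho_K\big(\gamma(s),\Pi^N(q(t))\big)\le|q(t)-\gamma(s)| .
\]
The function $\rho_K$ is continuous on $\Bd(K)\times\Bd(K)$. Letting
$N\to\infty$ and using the minimality of $\gamma$, we get
\[
L-s=\rho_K(\gamma(s),\gamma(L))\le|q(t)-\gamma(s)|
=\Big|\int_s^L\gamma'(u\wedge t)\,du\Big| .
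\]
The integrand is a continuous unit vector, so it must be constant. Thus
$q(t)-\gamma(s)=(L-s)\gamma'(s)$. This vector is orthogonal to $n(s)$, which
contradicts (\ref{eq3.2}).

Finally, $q(s)-\gamma(s)\perp n(s)$, so by (\ref{eq3.1}),
\[
\ip{q'(s)}{q(t)-q(s)}=-(L-s)\kappa(s)\ip{n(s)}{q(t)-\gamma(s)}\ge0 ,
\]
which is (\ref{eq2.1}).
\end{proof}

\begin{theorem}\label{thm3.1}
Let $K\subset\R^d$, $d\ge2$, be a closed convex set with nonempty interior.
Every shortest path $\gamma$ in $\Bd(K)$ satisfies $\TC(\gamma)\le2c_d$. In
particular,
\[
\Theta_d\le\sqrt2\cdot4^d\qquad\text{and}\qquad\Theta_3\le32 .
\]
\end{theorem}

\begin{proof}
\textit{Step 1.} Assume (H). By Lemma~\ref{lem3.2} the involute is
self-contracted, and $|q(t)-\gamma(0)|\le t+(L-t)=L$ for all $t$.
Proposition~\ref{prop2.1} and (\ref{eq3.1}) yield
\[
\int_0^L(L-t)\kappa(t)\,dt\le c_dL .
\]
The reversed path $t\mapsto\gamma(L-t)$ is also a shortest path, so
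\[
\int_0^Lt\,\kappa(t)\,dt\le c_dL .
\]
Adding these inequalities and dividing by $L$ gives $\TC(\gamma)\le2c_d$.

\textit{Step 2.} Let $K$ be arbitrary. A path of length at most $L$ starting
at $\gamma(0)$ stays within distance $L$ of this point. We may therefore
intersect $K$ with the closed ball of radius $L+1$ about $\gamma(0)$, and
assume that $K$ is compact. After a translation, $0\in\Int(K)$. Choose convex
bodies $K_j$ satisfying (H) with $K\subset K_j\subset(1+1/j)K$.

Fix $0<a<b<L$. The path $(1+1/j)\gamma|_{[a,b]}$ avoids $\Int(K_j)$. Its image
under $\Pi_{K_j}$ lies in $\Bd(K_j)$, has length at most $(1+1/j)(b-a)$, and
has ends converging to $\gamma(a)$ and $\gamma(b)$. Let $\gamma_j$ be a
shortest path in $\Bd(K_j)$ with these ends, parametrized on $[a,b]$ with
constant speed. A subsequence of $\{\gamma_j\}$ converges uniformly to a
$1$-Lipschitz path in $\Bd(K)$ from $\gamma(a)$ to $\gamma(b)$. Since
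$\rho_K(\gamma(a),\gamma(b))=b-a$, the limit is a shortest path. By
Remark~\ref{rem2.2}(b) it equals $\gamma|_{[a,b]}$.

Step 1 and Remark~\ref{rem2.2}(a) now give $\TC(\gamma|_{[a,b]})\le2c_d$.
Letting $a\downarrow0$, $b\uparrow L$ and using lower semicontinuity once more,
we obtain $\TC(\gamma)\le2c_d$.

\textit{Step 3.} We have $\E|G|\le\sqrt d$ and
$\binom{2d}{d}\le4^d/\sqrt{\pi d}$. By (\ref{eq2.2}) and
Lemma~\ref{lem2.1}(i), $2c_d\le\sqrt2\cdot4^d$. For $d=3$ we have
$\E|G|=2\sqrt{2/\pi}$, so $2c_3=4/p_3\le32$.
\end{proof}

\begin{remark}
{\rm (a) Remark~\ref{rem2.2}(d) serves only to obtain the constant $32$.
Without it, the same proof gives $\Theta_3\le4\binom63=80$.

(b) A self-contracted curve lies in the ball with centre $q(L)$ and radius
$|q(0)-q(L)|$. Using this ball in Step 1 shows that, under (H),
\[
\TC(\gamma)\le c_d\big(|\gamma'(0)-w|+|\gamma'(L)-w|\big),\qquad
w=\frac{\gamma(L)-\gamma(0)}{L}.
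\]
Thus the total curvature is controlled by the chord and the two end tangents.

(c) Minimality cannot be dropped. A helix on a circular cylinder is a
geodesic, and its total curvature grows linearly with its length.}
\end{remark}

\section{Dependence of the bound on the dimension}

We now go in the opposite direction and realize a discrete self-contracted
curve on the unit sphere as the sequence of directions of a shortest path. Let
$v_0,\dots,v_N$ and $n_0,\dots,n_N$ be unit vectors in $\R^d$, and let
$\alpha>0$. We impose the following conditions.
\begin{description}
\item[(A1)] $\ip{n_k}{v_k}=0$ for $0\le k\le N$.
\item[(A2)] $v_{k-1}-v_k=\alpha(n_{k-1}+n_k)\ne0$ for $1\le k\le N$.
\item[(A3)] $-\ip{n_i}{v_k}>2\alpha$ for $0\le i\le k-2$, $k\le N$.
\end{description}

\begin{lemma}\label{lem4.1}
Under (A1)--(A3), $\ \Theta_d\ge\sum_{k=1}^N\angle(v_{k-1},v_k)$.
\end{lemma}

\begin{proof}
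\textit{Step 1.} By (A1) and (A2),
\[
\beta_k:=\ip{n_k}{v_{k-1}}=-\ip{n_{k-1}}{v_k}
=\alpha\big(1+\ip{n_{k-1}}{n_k}\big)>0 .
\]
Together with (A3) this gives
\begin{equation}\label{eq4.1}
\ip{n_i}{v_k}<0,\qquad i<k .
\end{equation}
Put $x_k^*=v_{k-1}/\beta_k$. Then $\ip{n_{k-1}}{x_k^*}=0$,
$\ip{n_k}{x_k^*}=1$ and, by (A2), $|x_k^*|-\ip{x_k^*}{v_k}=\alpha$. We claim
that for $i<k$,
\begin{equation}\label{eq4.2}
\ip{n_i}{x}=0,\quad\ip{n_k}{x}=1,\quad|x|-\ip{x}{v_k}\le\alpha
\quad\Longrightarrow\quad i=k-1,\ \ x=x_k^* .
\end{equation}
Indeed, let $w_i=v_k+\alpha(n_i+n_k)$. The assumptions in (\ref{eq4.2}) imply
$0<|x|\le\ip{x}{w_i}$. If $i\le k-2$, then
$|w_i|^2\le1+2\alpha\ip{n_i}{v_k}+4\alpha^2<1$ by (A3), a contradiction. So
$i=k-1$ and $w_i=v_{k-1}$. Hence $x$ is a positive multiple of $v_{k-1}$, and
(\ref{eq4.2}) follows.

\textit{Step 2.} For large $\lambda$ set $r_0=0$ and $r_k=\lambda^k$,
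$1\le k\le N$, and define
\[
K_\lambda=\{x:\ip{n_k}{x}\le r_k,\ 0\le k\le N\},\qquad
F_k=\{x\in K_\lambda:\ip{n_k}{x}=r_k\}.
\]
The polyhedron $K_\lambda$ has nonempty interior, its boundary is
$F_0\cup\dots\cup F_N$, and $0\in F_0$. By (\ref{eq4.1}), the point
$z_{N+1}=\lambda^Nn_N+\lambda^{N+1}v_N$ belongs to $F_N$ for large $\lambda$.

Let $1\le k\le N$ and $z\in F_k$. Put $y_k=\lambda^kx_k^*$ and
\[
u_j=\frac{n_{j-1}+n_j}{1+\ip{n_{j-1}}{n_j}},\qquad\text{so that}\quad
\ip{u_j}{n_{j-1}}=\ip{u_j}{n_j}=1 .
\]
Consider the polygonal line with vertices
\[
0,\quad r_1u_1,\quad\dots,\quad r_{k-1}u_{k-1},\quad y_k+r_{k-1}u_k,\quad z
\]
(for $k=1$ the vertices are $0,y_1,z$). Its successive edges lie in the
half-spaces $\{x:\ip{n_j}{x}\ge r_j\}$, $j=0,\dots,k$. So it avoids
$\Int(K_\lambda)$, and Remark~\ref{rem2.1}(b) gives
\begin{equation}\label{eq4.3}
\rho_{K_\lambda}(0,z)\le|y_k|+|z-y_k|+O(\lambda^{k-1}).
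\end{equation}
In particular there is a shortest path $\gamma_\lambda$ in $\Bd(K_\lambda)$
from $0$ to $z_{N+1}$.

\textit{Step 3.} By downward induction on $k=N+1,\dots,1$ we find points $z_k$
of $\gamma_\lambda$, each preceding $z_{k+1}$, with the following properties as
$\lambda\to\infty$:
\begin{enumerate}
\item[(a)] $z_k\in F_{k-1}$, and the arc of $\gamma_\lambda$ from $0$ to $z_k$
lies in $F_0\cup\dots\cup F_{k-1}$;
\item[(b)] $\lambda^{-k}z_k$ converges to a positive multiple of $v_{k-1}$.
\end{enumerate}
They hold for $k=N+1$. Suppose that they hold for $z=z_{k+1}$, where $k\ge1$.
Let $z_k$ be the first point of the arc from $0$ to $z$ that belongs to $F_k$.
Since $0\notin F_k$ and the faces are closed, $z_k\in F_i$ for some
$i=i(\lambda)<k$.

The arc from $0$ to $z$ is a shortest path, and its length is at least
$|z_k|+|z-z_k|$. Write $\hat z=z/|z|$, so that $\hat z\to v_k$. Since $|z|$ is
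of order $\lambda^{k+1}$,
\[
|z-y_k|=|z|-\ip{y_k}{v_k}+o(\lambda^k),\qquad\text{while}\qquad
|z-z_k|\ge|z|-\ip{z_k}{\hat z}.
\]
By (\ref{eq4.3}), the point $x=\lambda^{-k}z_k$ therefore satisfies
\[
|x|-\ip{x}{\hat z}\le\alpha+o(1),\qquad\ip{n_k}{x}=1,\qquad
0\le\ip{n_i}{x}\le1/\lambda .
\]
Take any sequence $\lambda\to\infty$ along which $i$ is constant. The points
$x$ remain bounded. Otherwise $x/|x|\to v_k$ along a subsequence, so that
$\ip{n_i}{v_k}\ge0$, contrary to (\ref{eq4.1}). Every limit point of $x$
satisfies the assumptions of (\ref{eq4.2}). Consequently $i=k-1$ for all large
$\lambda$, and $x\to x_k^*$. This proves (a) and (b) for $z_k$.

The polygonal line $0,z_1,\dots,z_{N+1}$ is inscribed in $\gamma_\lambda$. By
(b), the directions of its edges converge to $v_0,\dots,v_N$. Hence
$\liminf_{\lambda\to\infty}\TC(\gamma_\lambda)\ge\sum_k\angle(v_{k-1},v_k)$.
\end{proof}

The vectors $v_k$ will be sampled from a superposition of circular motions with
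widely separated frequencies.

\begin{lemma}\label{lem4.2}
Let $m\ge1$, $0<T<\pi$ and $\varepsilon>0$. There are positive numbers $a_j$,
$\omega_j$, $1\le j\le m$, with $\sum_ja_j^2=1$, such that the function
\[
f(\tau)=\sum_{j=1}^ma_j^2\,\omega_j\sin(\omega_j\tau)
\]
is positive on $(0,T]$ and satisfies $f'(0)\ge5^{m-1}/(1+\varepsilon)$.
\end{lemma}

\begin{proof}
Let $\omega_1=1$, $f_1(\tau)=\sin\tau$ and
\[
f_{j+1}(\tau)=f_j(\tau)+4f_j'(0)\,\frac{\sin(\omega_{j+1}\tau)}{\omega_{j+1}},
\]
so that $f_j'(0)=5^{j-1}$. Suppose that $f_j>0$ on $(0,T]$. For $x\ge0$,
\[
-\sin x\le\min\big(1,(x-\pi)^+\big)\le\frac{x}{\pi+1}.
\]
Hence $f_{j+1}(\tau)\ge f_j(\tau)-\frac{4}{\pi+1}f_j'(0)\tau$. As $4<\pi+1$, the
right-hand side is positive on an interval $(0,\tau_0]$ that does not depend on
$\omega_{j+1}$. On $[\tau_0,T]$ we have $f_{j+1}>0$ once $\omega_{j+1}$ is large
enough.

We obtain in this way
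$f_m(\tau)=\sum_jb_j\omega_j^{-1}\sin(\omega_j\tau)>0$ on $(0,T]$, where $b_1=1$
and $b_j=4\cdot5^{j-2}$ for $j\ge2$. The frequencies can be taken so large that
$Z=\sum_jb_j\omega_j^{-2}\le1+\varepsilon$. Put $a_j^2=b_j\omega_j^{-2}/Z$. Then
$f=f_m/Z$ has the required properties.
\end{proof}

\begin{theorem}\label{thm4.1}
For every $d\ge2$,
\[
\Theta_d\ge\pi\cdot5^{(\lfloor d/2\rfloor-1)/2}.
\]
\end{theorem}

\begin{proof}
Let $m=\lfloor d/2\rfloor$ and regard $\mathbb{C}^m=\R^{2m}$ as a subspace of
$\R^d$. Take $a_j$, $\omega_j$ and $f$ from Lemma~\ref{lem4.2}. For large $N$ put
\[
h=T/N,\qquad\theta_j=\tan(\omega_jh/2),\qquad
\alpha=\Big(\sum_ja_j^2\theta_j^2\Big)^{1/2},
\]
and, with $\mathrm i=\sqrt{-1}$, define the unit vectors
\[
v_k=\big(a_je^{\mathrm i\omega_jkh}\big)_{j\le m},\qquad
n_k=-\frac1\alpha\big(\mathrm i\,\theta_ja_je^{\mathrm i\omega_jkh}\big)_{j\le m},
\qquad0\le k\le N .
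\]
Condition (A1) is clear. Condition (A2) follows from the identity
$e^{\mathrm i\omega_jh}-1=\mathrm i\,\theta_j(1+e^{\mathrm i\omega_jh})$.

To check (A3), let $l=k-i\in\{2,\dots,N\}$. Since
$\theta_j=\omega_jh/2+O(h^3)$, we have, uniformly in $l$,
\[
-\alpha\ip{n_i}{v_k}=\sum_ja_j^2\theta_j\sin(\omega_jlh)
=\frac h2f(lh)+O(h^3),\qquad
2\alpha^2=\frac{h^2}{2}f'(0)+O(h^4).
\]
There is $\tau_1>0$ such that $f(\tau)\ge\frac34f'(0)\tau$ on $[0,\tau_1]$, and
$f$ has a positive minimum on $[\tau_1,T]$. So for small $h$ we have
$f(lh)\ge\frac32hf'(0)$ for all $2\le l\le N$. Therefore
$-\alpha\ip{n_i}{v_k}>2\alpha^2$, which is (A3).

The curve $\tau\mapsto(a_je^{\mathrm i\omega_j\tau})_{j\le m}$ has constant speed
$\sqrt{f'(0)}$. Applying Lemma~\ref{lem4.1} and letting $N\to\infty$, we get
\[
\Theta_d\ge T\sqrt{f'(0)}\ge T\,\frac{5^{(m-1)/2}}{\sqrt{1+\varepsilon}} .
\]
It remains to let $T\uparrow\pi$ and $\varepsilon\downarrow0$.
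\end{proof}

\begin{remark}
{\rm Intersecting $K_\lambda$ with a sufficiently large cube leaves
$\gamma_\lambda$ a shortest path. Thus the total curvature can be exponentially
large in $d$ already on convex polytopes, and Theorem~\ref{thm3.1} has no
version with a constant that is polynomial in the dimension.}
\end{remark}

\end{document}
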